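# Gromov–Hausdorff Stability of Curvature Measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask whether the curvature measures of a closed Riemannian manifold can be recovered from an approximate knowledge of its distances. Our main result is that all of them can, together with their anisotropic versions, under a lower bound on the curvature operator and on the volume. Along a Gromov–Hausdorff convergent sequence these measures converge weakly, and their limits depend only on the limit space, however singular it is. This proves the continuity conjecture of Alesker and Petrunin for lower bounds on the curvature operator, in every dimension and in a localized form.

**Key-words:** curvature measures, intrinsic volumes, Gromov–Hausdorff distance, Alexandrov space, distance function.

## 1 Introduction

**Motivation.** Chazal, Cohen-Steiner, Lieutier and Thibert [7] showed that curvature, once integrated against a Lipschitz function, survives small Hausdorff perturbations of a shape. Their hypothesis, a lower bound on the $\mu$-reach, comes from the critical point theory of distance functions. Their proof uses the ambient space twice: to form offsets, and to project one offset onto the other.

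By Weyl's theorem [21], the curvature measures of a closed submanifold depend only on its intrinsic metric. One may therefore ask for a stability theorem with no ambient space. If the distances in two manifolds nearly agree, do their curvature measures nearly agree? Alesker, in joint work with Petrunin, conjectured that the total masses do, under a lower bound on sectional curvature and in the absence of collapse [1, Section 3].

There are two obstacles. The densities are polynomials of high degree in the curvature tensor, so they do not pass to weak limits. Moreover, curvature concentrates on the singular set of the limit, which may be dense, and near that set no well-controlled map from one manifold to the other is available.

**Related previous works.** The conjecture is known for the volume [6] and, by Perelman's stability theorem, for the Euler characteristic. Closest to our work is the theorem of Lebedeva and Petrunin [15], which builds on [19]. It gives weak convergence of the curvature tensor under a lower sectional bound, and so settles the measures that are linear in the curvature. Cheeger, Müller and Schrader [8] treat all degrees for fat piecewise flat approximations of a smooth manifold. Cohen-Steiner and Commaret [9] prove continuity of normal cycles in Euclidean space, given a mass bound. Fujioka [10] treats the Euler characteristic under collapse.

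**Contributions.** We prove the conjecture for the measures of all degrees and for arbitrary non-collapsed limits, assuming that the curvature *operator* is bounded below. From dimension four on, this is stronger than the sectional bound of [1], and we do not settle that case. To our knowledge, no such result was available in degree at least two.

Instead of mapping one manifold to the other, we work on their product and move the metric continuously from one factor to the other. A concave function that pulls the two factors together replaces the projection of [7]. Baire's theorem replaces an induction on singular strata.

Several ingredients are borrowed. Our weighted measure is a Riemannian form of the Wills functional [20, 3], and is related to the Mathai–Quillen form [16]. Strictly concave functions are due to Perelman [17] and Kapovitch [14]. The packing argument of Lemma 1 is standard in Alexandrov geometry [2]. Positivity of Gauss–Bonnet integrands for nonnegative curvature operators is classical [5], and was recently used for curvature bounds in [11]. The interpolation on the product is modelled on Slepian's Gaussian interpolation and on Kružkov's doubling of variables.

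**Outline.** Sections 2 and 3 contain the background, and Section 4 states the results. Section 5 studies a single manifold and Section 6 a convergent sequence. Section 7 compares two sequences and completes the proof.

## 2 Definitions and background on distance functions

### 2.1 Smoothings and lifts

A *smoothing* of a compact metric space $Y$ is a sequence of closed connected Riemannian $m$-manifolds $(N_i,G_i)$ converging to $Y$ in the Gromov–Hausdorff sense, where $m=\dim Y$ and the curvature operators are uniformly bounded below. Borel approximations $N_i\to Y$ are part of the data, and we use them to push measures to $Y$. Products and constant rescalings of smoothings are smoothings.

The symbol $\lim$ denotes the limit along a fixed free ultrafilter, in the weak sense for measures. We often omit the index $i$, and constants never depend on it.

**Definition 1.** A *semiconcave lift* of a function $u$ on a ball of $Y$ is a sequence of smooth functions $u_i$ on the corresponding balls of $N_i$ that converges uniformly to $u$ and satisfies $|du_i|\le C$ and $\nabla^2u_i\le CG_i$. A *lift* is a difference of two semiconcave lifts. When two smoothings are compared, a *test function* is a difference of two functions, each of which has a semiconcave lift to both.

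If $U=u-v$, then
$$\pm\nabla^2U_i\le 2CG_i-\nabla^2(u_i+v_i).\tag{1}$$
It follows from (1) and the chain rule that a semiconcave function $\Psi$ of finitely many test functions is a test function (mollify $\Psi$). In particular, test functions form an algebra.

We write $|xx'|$ for the distance, fix a countable dense set $Q\subset Y$, and put $y_q=|q\,\cdot\,|$. The function $y_q^2$ is uniformly semiconcave on $N_i$, and so is $y_q$ away from $q$. Semiconcave functions on a manifold can be smoothed with arbitrarily small loss in the Lipschitz and concavity constants [13]. So these functions lift to every smoothing. A *cutoff* is a compactly supported smooth function of finitely many $y_q^2$. Cutoffs are dense among compactly supported continuous functions.

### 2.2 The gradient and critical points

The space $Y$ is an Alexandrov space with $\mathcal H^m(Y)>0$. Let $\Sigma_x$ be its compact space of directions at $x$, and put $\langle\xi,w\rangle=\cos\angle(\xi,w)$. Let $\Uparrow_x^q\subset\Sigma_x$ be the set of directions of shortest paths to $q$. We use the following facts [2, 6, 18].

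- **(F1)** One has $d_xy_q(w)=-\max_{\xi\in\Uparrow_x^q}\langle\xi,w\rangle$. Every open subset of $\Sigma_x$ that is nonempty contains $\Uparrow_x^q$ for some $q\in Q\setminus\{x\}$.
- **(F2)** For semiconcave $u$, put $|\nabla u|(x)=\max(0,\max_{\Sigma_x}d_xu)$. There is $\xi\in\Sigma_x$ with $d_xu\le|\nabla u|(x)\,\langle\xi,\cdot\rangle$. The point $x$ is *critical* if $|\nabla u|(x)=0$.
- **(F3)** If $\angle(e^+,e^-)=\pi$, then $\langle e^+,\cdot\rangle=-\langle e^-,\cdot\rangle$. The directions having such an antipode form the unit sphere of a Euclidean factor of the tangent cone.
- **(F4)** Angles between converging shortest paths are lower semicontinuous, also along $N_i\to Y$.

**Lemma 1.** *There are a finite set $Q_0\subset Q$ and $c>0$ such that, for large $i$, every $v\in T_xN_i$ satisfies $\max_{q\in Q_0}|\langle\log_xq_i,v\rangle|\ge c|v|$, for any choice of shortest paths from $x$ to the points $q_i\to q$.*

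**Proof.** A maximal $\varepsilon$-separated set $Q_0\subset Q$ has at least $c_0\varepsilon^{-m}$ points. By Toponogov's theorem, the vectors $\log_xq_i$ are $c_1\varepsilon$-separated and lie in a ball of bounded radius. A slab of width $2\varepsilon$ contains at most $C\varepsilon^{1-m}$ of them. Take $\varepsilon$ small and $c=\varepsilon$. $\square$

**Lemma 2.** *Let $x\in Y$ and $0<\varepsilon<1/4$. There is a finite family $y=(y_q)_{q\in F}$, with $F\subset Q\setminus\{x\}$, such that for $x'$ near $x$*
$$\min_{q\in F}\big(y_q(x')-y_q(x)\big)\le-\tfrac12|xx'|.\tag{2}$$
*Moreover, for each semiconcave $u$ there is $b\in[0,\infty)^F$ with $|b|_1\le|\nabla u|(x)/(1-\varepsilon)$ such that $x$ is critical for $u+b\cdot y$.*

**Proof.** By (F1) and compactness, choose $F$ so that every $\xi\in\Sigma_x$ is within $\varepsilon$ of all of $\Uparrow_x^q$ for some $q\in F$. Then (2) follows from semiconcavity.

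Let $s=|\nabla u|(x)$, take $\xi$ as in (F2), and let $q$ correspond to $\xi$. Then $|\nabla(u+sy_q)|(x)\le\varepsilon s$. Iterate and sum the geometric series. $\square$

**Lemma 3.** *Let $p\in Y$.*

*(a) Given $\sigma,\Lambda>0$, there is a function $h$ near $p$ with a lift satisfying $|dh_i|\le\sigma$ and $\nabla^2h_i\le-\Lambda G_i$. The same $h$ serves two given smoothings.*

*(b) On arbitrarily small balls around $p_i$ there are smooth concave functions $H_i$ such that $\{H_i\ge0\}$ is compact and geodesically convex, and $H_i\ge\tau>0$ on a ball of fixed radius.*

**Proof.** (a) Put $\rho_q=(y_q^2-y_q(p)^2)/2$ and $h=\varepsilon\sum_{q\in Q_0}(\rho_q-A\rho_q^2)$, and use the same formula on $N_i$. Where all $|\rho_q|\le1/(4A)$, this function is $C\varepsilon$-Lipschitz. By Lemma 1, its second derivative along unit speed geodesics is at most $\varepsilon(C-2Ac^2)$ in the barrier sense. Choose $\varepsilon$, then $A$, and smooth.

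(b) Take $y$ as in Lemma 2 at $p$. Take $h$ as in (a), with $\sigma=1/4$ and $\Lambda$ larger than the semiconcavity constants of the $y_q$. The function $h+\min_q(y_q-y_q(p))$ is strictly concave, also on $N_i$. On $Y$ it is at most $h(p)-|p\,\cdot\,|/4$. Subtract a constant slightly below $h(p)$ and smooth. $\square$

### 2.3 A countable cover

Fix a finite family $y=(y_q)_{q\in F}$, a rational vector $a\ge0$, a point $o\in Q$, and positive rationals $\sigma,L,r$. Require $|oq|>3r$ for $q\in F$ and $32L|F|r\le\sigma$.

**Definition 2.** The associated *piece* $S$ is the set of $x\in\bar B(o,r)$ for which there is $b$ with $|b-a|_1\le\sigma$ such that every $x'\in B(o,2r)$ satisfies (2) and
$$b\cdot y(x')\le b\cdot y(x)+L|xx'|^2.$$

Pieces are closed, and there are countably many of them.

**Lemma 4.** *(a) Suppose that (2) holds near $x$ and that $x$ is critical for $b\cdot y$, with $b\ge0$. Then $x$ lies in a piece with data $y,a,\sigma$ whenever $|a-b|_1\le\sigma$. For each $\sigma$, the pieces with all $a_q\ge1$ cover $Y$.*

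*(b) For each nonempty piece there is a semiconcave function $\Psi$ on $\mathbb R^F$ such that $a\cdot y\le\Psi(y)$ on $B(o,2r)$, with equality on $S$. It is $2\sigma$-Lipschitz for the sup norm on the cube $|\,\cdot-y(o)|_\infty\le3r$.*

**Proof.** (a) Semiconcavity provides $L$, and we then take $r$ small. For the second claim, apply Lemma 2 to $u=\sum_qy_q$.

(b) With $b_x$ as in Definition 2, put
$$\Psi(z)=\inf_{x\in S}\Big\{a\cdot y(x)+(a-b_x)\cdot(z-y(x))+4L|z-y(x)|^2\Big\}.$$
By (2), $|xx'|^2\le4|y(x')-y(x)|^2$, which gives $a\cdot y\le\Psi(y)$. Taking $x=x'$ gives equality on $S$. On the cube, each function in the infimum has a gradient of $\ell^1$-norm at most $\sigma+32L|F|r\le2\sigma$. $\square$

## 3 Definitions and background on curvature measures

### 3.1 Double forms

On a Riemannian $m$-manifold $(N,G)$, the symmetric bilinear forms on the spaces $\Lambda^pTN$ form a commutative graded algebra, with product
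$$(\alpha\otimes\alpha)(\beta\otimes\beta)=(\alpha\wedge\beta)\otimes(\alpha\wedge\beta).$$
We write $[\omega]$ for the density obtained by evaluating the degree $m$ part of $\omega$ on the unit $m$-vector and multiplying by $d\mathrm{vol}$. For $B$ of degree one, $[e^B]=\det B\,d\mathrm{vol}$. The symmetrized product of two covectors is written $\alpha\odot\beta$.

The curvature operator $R$ has degree two, and $R=G^2/2$ on the unit sphere. For an isometric embedding in Euclidean space, with second fundamental form $II$, the Gauss equation reads $R=\frac12\sum_\alpha II_\alpha^2$. Hence, for a standard Gaussian normal vector $\nu$,
$$\mathbb E\,e^{-II_\nu}=e^R.\tag{3}$$

Write $|\omega|\le\Omega$ if both $\Omega\pm\omega$ are positive semidefinite. Products of positive semidefinite forms are positive semidefinite. Expanding $(\Omega\pm\omega)(\Omega'\pm\omega')$ therefore gives
$$|\omega|\le\Omega\ \text{ and }\ |\omega'|\le\Omega'\quad\Longrightarrow\quad|\omega\omega'|\le\Omega\Omega'.\tag{4}$$

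### 3.2 Curvature measures

**Definition 3.** Let $(M,g)$ have dimension $n=j+2k$. Its *curvature measure* and, for $j\ge1$ and a symmetric 2-tensor $h$, its *anisotropic curvature measure* are
$$\Phi_j(M)=\frac{[R^kg^j]}{(2\pi)^kk!\,j!},\qquad \Phi_j(M;h)=\frac{[hR^kg^{j-1}]}{(2\pi)^kk!\,(j-1)!}.$$

The total mass of $\Phi_j(M)$ is the intrinsic volume $V_j(M)$. The values $k=0$, $k=1$ and $j=0$ give the volume, a multiple of the scalar curvature, and the Gauss–Bonnet integrand. The anisotropic measures are the Einstein tensor and its higher analogues, paired with $h$.

### 3.3 A weighted measure

For a smooth function $U$ on $(N,G)$, put
$$\mu_{G,U}=(2\pi)^{-m/2}e^{U-|dU|^2/2}\big[e^{R+G-\nabla^2U}\big],$$
$$T_{G,U}(h)=(2\pi)^{-m/2}e^{U-|dU|^2/2}\big[h\,e^{R+G-\nabla^2U}\big].$$
These are generating functions for the curvature measures:
$$\mu_{\lambda g,0}=\sum_j\Big(\frac{\lambda}{2\pi}\Big)^{j/2}\Phi_j(M),\qquad \lambda\,T_{\lambda g,0}(h)=\sum_{j\ge1}\Big(\frac{\lambda}{2\pi}\Big)^{j/2}\Phi_j(M;h).\tag{5}$$

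## 4 Stability results

### 4.1 Curvature measures of a limit space

**Theorem 1.** *Let $M_i$ be closed connected Riemannian $n$-manifolds with curvature operators uniformly bounded below. Suppose that they converge in the Gromov–Hausdorff sense to a compact space $X$ of dimension $n$.*

*Then each sequence $\Phi_j(M_i)$ converges weakly to a finite signed measure $\Phi_j(X)$ that depends only on the metric space $X$. In particular, $V_j(M_i)$ converges to a number that depends only on $X$.*

*For $p_i\to p$ and $q_i\to q$, the measures $\Phi_j\big(M_i;\,d(y_{p_i}^2)\odot d(y_{q_i}^2)\big)$ also converge, to a limit that depends only on $(X,p,q)$.*

The proof occupies Sections 5 to 7.

Any one smoothing computes $\Phi_j(X)$. For smooth $X$, the constant sequence gives the usual measures. One may also use the Ricci flows issued from $X$ constructed in [4].

For a singular example, let $X$ be the product of the surfaces of two cubes. Along every smoothing, whether or not it is a product, the Gauss–Bonnet integrand converges to $64$ atoms of mass $1/16$.

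### 4.2 Two close manifolds

**Theorem 2.** *Given $n$ and $D,v,\eta>0$, there is $\varepsilon>0$ with the following property. Let $M$ and $M'$ be closed connected $n$-manifolds with curvature operator at least $-1$, diameter at most $D$ and volume at least $v$. Let $\pi:M\to M'$ be a Borel $\varepsilon$-approximation. Then, for every $j$ and every $1$-Lipschitz function $f$ on $M'$ with $|f|\le1$,*
$$\Big|\int_Mf\circ\pi\;d\Phi_j(M)-\int_{M'}f\;d\Phi_j(M')\Big|\le\eta.$$

**Proof.** Otherwise there are counterexamples $M_i,M_i',\pi_i,f_i$ with $\varepsilon\to0$. After passing to a subsequence, $M_i'$ converges to a space $X$, and $f_i$ converges uniformly. The volume bound gives $\dim X=n$ [6]. Composing with $\pi_i$ makes $M_i$ a second smoothing of $X$. By Theorem 1 the two integrals have the same limit, a contradiction. $\square$

Some bound on curvature and on volume is needed. Without the first, tiny handles change $V_0$. Without the second, a tiny sphere is close to a tiny flat torus.

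## 5 About the weighted measure of a single manifold

We abbreviate $\int\zeta\,d\mu$ by $\mu(\zeta)$.

**Lemma 5.** *For a smooth compactly supported function $\zeta$, a smooth function $w$ and a symmetric 2-tensor $h$,*
$$\partial_t\big|_0\,\mu_{G,U+tw}(\zeta)=\mu_{G,U}(\zeta w)+\int T_{G,U}(d\zeta\odot dw),\tag{6}$$
$$\partial_t\big|_0\,\mu_{G+th,U}(\zeta)=\tfrac12\,\partial_t\big|_0\int T_{G,U+t\zeta}(h).\tag{7}$$

**Proof.** The identities are local, so we may assume that $N$ is closed. Choose an isometric embedding $\iota:N\to\mathbb R^L$ and put $F_z=U-\frac12|z-\iota|^2$.

A point $x$ is critical for $F_z$ exactly when
$$z=Z(x,\nu):=\iota(x)-\nabla U(x)+\nu$$
for a normal vector $\nu$. The Jacobian of $Z$ is $\det(G-\nabla^2U-II_\nu)=\det(-\nabla^2F_z)$. The critical value is $S=U-\frac12|dU|^2-\frac12|\nu|^2$. By (3) and the area formula, the total mass $\mathcal W_G(U)$ of $\mu_{G,U}$ satisfies
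$$(2\pi)^{L/2}\,\mathcal W_G(U)=\int e^S\,Z^*dz=\int_{\mathbb R^L}\sum_{x\in\mathrm{Crit}F_z}\mathrm{sign}\det(-\nabla^2F_z)\,e^{F_z(x)}\,dz.\tag{8}$$

We have $dS=-\langle Z-\iota,dZ\rangle$. Along $U+tw$ we have $\dot S=w-\langle Z-\iota,\dot Z\rangle$. Differentiate the middle term of (8) and apply Stokes' theorem. The terms containing $\dot Z$ cancel, so
$$\partial_t\big|_0\,\mathcal W_G(U+tw)=\mu_{G,U}(w).$$

The operator $w\mapsto\partial_t|_0\,\mu_{G,U+tw}$ is thus a second variation, and so it is formally self-adjoint. It has order two, its principal part is $-T_{G,U}(\nabla^2w)$, and it sends $1$ to $\mu_{G,U}$. These properties determine it and give (6).

Next apply (8) to the embedding $(\iota,\sqrt t\,w)$. With $z$ a standard real Gaussian variable, this gives
$$\mathcal W_{G+t\,dw\odot dw}(U)=\mathbb E\,\mathcal W_G\big(U+z\sqrt t\,w-\tfrac t2w^2\big).$$
By (6), the derivative at $t=0$ is $\frac12\int T_{G,U}(dw\odot dw)$. By Nash's theorem, every $h$ is a finite linear combination of tensors $dw\odot dw$. Hence
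$$\partial_t\big|_0\,\mathcal W_{G+th}(U)=\tfrac12\int T_{G,U}(h).$$
Differentiating this identity in the direction $\zeta$ gives (7). $\square$

**Lemma 6.** *Let $U$ be smooth on a product $N_1\times N_2$. Suppose that each $U(x_1,\cdot)$ has exactly one critical point $x_2(x_1)$, and that it is a nondegenerate maximum. Put $\hat U(x_1)=U(x_1,x_2(x_1))$, and define $\hat\zeta$ likewise for compactly supported $\zeta$. If $G_1^\varepsilon\to G_1$ smoothly as $\varepsilon\to0$, then*
$$\mu_{G_1^\varepsilon+\varepsilon G_2,\,U}(\zeta)\longrightarrow\mu_{G_1,\hat U}(\hat\zeta).$$

**Proof.** Scaling $G_2$ does not change the connection, and it multiplies $R_2$ by $\varepsilon$. With $m_2=\dim N_2$, the only singular factor in the density is
$$(2\pi\varepsilon)^{-m_2/2}\,e^{-|d_2U|^2/2\varepsilon}.$$
On each fibre it converges to the Dirac mass at $x_2(x_1)$, divided by $\det(-\nabla_{22}^2U)$.

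At that point, $\nabla^2\hat U$ is the Schur complement of $\nabla^2_{22}U$ in $\nabla^2U$. By (3) and the block determinant formula, $[e^{R_1+G_1-\nabla^2U}]$ factors as $\det(-\nabla^2_{22}U)\,d\mathrm{vol}_2$ times $[e^{R_1+G_1-\nabla^2\hat U}]$. $\square$

**Lemma 7.** *There are constants $\varepsilon_m\in(0,\frac12)$ and $C_m$ with the following property. Let $H$ be smooth and concave, with $\Omega=\{H\ge0\}$ compact and geodesically convex. Suppose that $W=-\nabla^2U>0$ and $R+\varepsilon_mW^2\ge0$ on $\Omega$. Then, for every $\tau>0$,*
$$\int_{\{H\ge\tau\}}e^{-|dU|^2/2}\sum_k\big[(R+W^2)^kW^{m-2k}\big]\le C_m.$$

**Proof.** We may assume $\max H\ge\tau$. Let $\psi$ be smooth, concave and nondecreasing, zero on $[\tau,\infty)$, and equal to $\log t$ plus a constant near $0$. Replace $U$ by $U+\psi(H)$. This increases $W$, so the hypotheses persist by (4).

The change of variables in the proof of Lemma 5, applied to $U+\langle z,\iota\rangle$, shows that
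$$(2\pi)^{-m/2}\int_\Omega e^{-|dU|^2/2}\big[e^{R+W}\big]$$
is the Gaussian average over $z$ of the signed number of critical points of $U+\langle z,\iota\rangle$. The integrals converge absolutely, since $|dU|\asymp1/H$ near $\partial\Omega$ while $W$ grows polynomially in $1/H$.

For every $z$, the gradient points inward near $\partial\Omega$. The signed count is therefore the same as for $z=0$, where strict concavity makes it equal to $1$.

Finally, write $e^{R+W}=e^{R+\varepsilon_mW^2}\,e^{W-\varepsilon_mW^2}$. For small $\varepsilon_m$, the coefficients of $e^{t-\varepsilon_mt^2}$ up to degree $m$ are positive. Hence $[e^{R+W}]$ is a combination, with positive coefficients, of all the nonnegative densities $[(R+\varepsilon_mW^2)^kW^{m-2k}]$. Expanding $R+W^2=(R+\varepsilon_mW^2)+(1-\varepsilon_m)W^2$ gives the claim. $\square$

## 6 Limits along a smoothing

Fix a smoothing $(N_i,G_i)$ of $Y$, and $C_1\ge1$ such that $R+\varepsilon_mC_1^2G^2\ge0$.

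**Proposition 1.** *Suppose that $|du_i|\le C_0$ and $\nabla^2u_i\le C_0G_i$ on a fixed ball, and put $W=(C_0+C_1)G_i-\nabla^2u_i$. On each smaller ball, the nonnegative densities $[(R+W^2)^kW^{m-2k}]$ have integrals bounded by a constant that depends on $u_i$ only through $C_0$.*

**Proof.** Near any point, take $h$ from Lemma 3(a) with $\sigma=\Lambda=1$, and $H$ from Lemma 3(b). Apply Lemma 7 to $U=u_i+(C_0+C_1)h_i$. Its gradient is bounded and $-\nabla^2U\ge W$. Conclude by (4) and a finite cover. $\square$

Given finitely many lifts, (1) provides such a $W$ that dominates $G$ and all their Hessians, up to a constant. Also $|R|\le R+W^2$. By (4), the measures $\mu_{G,U}$ and $T_{G,U}(G)$ therefore have locally bounded total variation.

The same bounds hold for $U+tw$, locally uniformly in $t\in\mathbb C$. Consequently, **the limits are entire functions of such parameters, and differentiation in them commutes with $\lim$.**

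Consider a sequence $\Theta_i$ of smooth fields of linear maps from symmetric 2-tensors to densities. Call it *admissible* if it has the following two properties.

- It is nonnegative on positive semidefinite tensors.
- For all $u_i$ as in Proposition 1, the integrals of $\Theta_i(C_0G_i-\nabla^2u_i)$ are locally bounded in terms of $C_0$.

The sequence $h\mapsto\sum_k[h(R+W^2)^kW^{m-1-2k}]$ is admissible: apply Proposition 1 to the sum of the two semiconcave functions involved. By (4), a multiple of it dominates $T_{G,U}$ and $\partial_tT_{G,U+t\zeta}$. These are therefore differences of admissible sequences.

**Lemma 8.** *Let $\Theta_i$ be admissible, and let $w_i,w_i'$ be lifts of $w,w'$. Then the measure $\lim\Theta_i(dw_i\odot dw_i')$ vanishes on the set $\{w=0\}$. In particular, it does not depend on the lifts.*

**Proof.** By the Cauchy–Schwarz inequality, we may take $w_i'=w_i$. Write $w_i=u_i-v_i$ and put
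$$\phi_i=u_i+v_i-\sqrt{w_i^2+\eta^2}.$$
By (1), the $\phi_i$ are Lipschitz and semiconcave uniformly in $\eta$. On $\{|w_i|\le\eta\}$ they satisfy $\nabla^2\phi_i\le2CG_i-dw_i\odot dw_i/(3\eta)$. So $\Theta_i(dw_i\odot dw_i)$ gives this set a mass that is locally $O(\eta)$. Let $\eta\to0$. $\square$

The next result says that, as seen by $\Theta$, the metric tensor is determined by the distance functions of the limit. Here $Q$ is a countable dense subset of $X$.

**Proposition 2.** *Consider finitely many admissible sequences. Each one lives on a ball in its own product $M_i\times P_i$, where $(M_i,g)$ is a smoothing of $X$ and $P_i$ is any smoothing. For every $\eta>0$ there are a countable Borel partition of $X$ into sets $E$, and finite sets $F_E\subset Q\setminus E$, such that each of the sequences satisfies, over each $E$,*
$$\Big|\lim\Theta(g)-\sum_{q\in F_E}\lim\Theta(dy_q\odot dy_q)\Big|\le\eta\,\lim\Theta(g).$$

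**Proof.** *Step 1: a measure on directions.* Consider one sequence, with $P_i\to Y$. Diagonalizing $\Theta_i$ gives a measure $\gamma_i$ on pairs consisting of a point and a unit vector $v$ tangent to $M_i$. It satisfies $\Theta_i(h)=\int h(v,v)\,d\gamma_i$ for tensors $h$ on $M_i$.

Almost every pair avoids the cut loci of all the $q_i$, and so has well defined numbers $\ell_q=dy_{q_i}(v)$. Push $\gamma_i$ to $X\times Y\times[-1,1]^Q$ and let $\gamma$ be the limit.

On a fixed manifold, the gradients of the smoothings of $y_{q_i}$ converge almost everywhere. We can thus choose lifts of $y_q$ whose derivatives approximate $\ell_q$ in $L^2(\gamma_i)$. Then $\lim\Theta(g)$ and $\lim\Theta(dy_q\odot dy_q)$ are the projections of $\gamma$ and $\ell_q^2\gamma$.

At a point with coordinates $x\in X$ and $\ell$, we use only $q\ne x$, and we put $s=\sup_q|\ell_q|$. Lemma 1 gives $s>0$ on the support of $\gamma$.

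*Step 2: a gradient inequality.* We claim that, $\gamma$-almost everywhere, every finitely supported $b\ge0$ satisfies
$$|b\cdot\ell|\le s\,|\nabla(b\cdot y)|(x).\tag{9}$$

For a piece $S$, the function $\Psi(y)-a\cdot y$ of Lemma 4 vanishes on $S$. Lemma 8 and the Lipschitz bound on $\Psi$ give $|a\cdot\ell|\le2\sigma$ almost everywhere over $S$. Discard the exceptional sets of all pieces.

If $x$ is critical for $b\cdot y$, enlarge the family with zero coefficients so that (2) holds. Lemma 4(a) then gives $|b\cdot\ell|\le3\sigma$ for every $\sigma$, so $b\cdot\ell=0$. For general $b$, Lemma 2 gives $b'\ge0$ such that $x$ is critical for $(b+b')\cdot y$ and $|b'|_1\le|\nabla(b\cdot y)|(x)/(1-\varepsilon)$. Thus $|b\cdot\ell|=|b'\cdot\ell|\le s|b'|_1$, and (9) follows.

*Step 3: $\ell$ comes from a direction with an antipode.* Fix a point of the support of $\gamma$ where (9) holds. Choose a sequence of points $q$ with $|\ell_q|\to s$. By (9), $|\nabla y_q|(x)\to1$. By (F1), along a subsequence the sets $\Uparrow_x^q$ shrink to a direction that has an antipode.

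We thus get antipodal directions $e^\pm$, and sequences of points $q^\pm$ whose direction sets shrink to $e^\pm$. By (F3), the slope of $y_{q^+}+y_{q^-}$ at $x$ tends to $0$. So by (9) we can label them so that $\ell_{q^\pm}\to\mp s$.

For any $q$ and $t>0$, apply (9) to $y_{q^\mp}+ty_q$ and pass to the limit in $q^\mp$. This gives
$$s\pm t\ell_q\le s\max_{w\in\Sigma_x}\big(\langle e^\pm,w\rangle+t\,d_xy_q(w)\big)=s\big(1+t\,d_xy_q(e^\pm)+o(t)\big).$$
Hence $\pm\ell_q\le s\,d_xy_q(e^\pm)$. By (F1) and (F3), these two inequalities say that
$$\ell_q=-s\langle\xi,e^+\rangle\qquad\text{for every }\xi\in\Uparrow_x^q.\tag{10}$$

*Step 4: $s=1$.* Our point is a subsequential limit of pairs with vectors $v_i\in T_{x_i}M_i$. Fix $q^\pm$ whose direction sets lie within $\delta$ of $e^\pm$, and let $a_i^\pm$ be the directions from $x_i$ to $q_i^\pm$. For $q\in Q_0\setminus\{x\}$, let $\xi_i$ be the direction from $x_i$ to $q_i$. We may assume that these shortest paths converge, to one with direction $\xi\in\Uparrow_x^q$.

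By (F4), up to $o(1)$,
$$\angle(a_i^\pm,\xi_i)\ge\angle(e^\pm,\xi)-\delta,\qquad\angle(a_i^+,a_i^-)\ge\pi-2\delta.$$
These three angles sum to at most $2\pi$, so $\angle(a_i^+,\xi_i)$ is within $3\delta+o(1)$ of $\angle(e^+,\xi)$. By (10), $|\langle v_i-sa_i^+,\xi_i\rangle|\le3\delta+o(1)$. Lemma 1 then gives $|v_i-sa_i^+|\le C\delta+o(1)$. Both $v_i$ and $a_i^+$ are unit vectors and $\delta$ is arbitrary, so $s=1$.

*Step 5: the partition.* For each $x$, choose $F\subset Q\setminus\{x\}$ whose direction sets are close to an orthonormal basis of the Euclidean factor in (F3). By (10), every $\ell$ as above over $x$ satisfies
$$\Big|\sum_{q\in F}\ell_q^2-1\Big|\le\eta.$$

Project the measures $\gamma$ of all the given sequences to $X\times[-1,1]^Q$, add them, and disintegrate over $X$. For each finite $F$, the set of $x\notin F$ where this inequality holds almost surely for the conditional measure is measurable. These countably many sets cover almost all of $X$, and they yield the partition. $\square$

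## 7 From the product of two manifolds to each factor

Fix two smoothings $(M_i,g)$ and $(M_i',g')$ of $X$. A *datum* consists of:

- a smoothing $(P_i,g_P)$ of some space $Y$, possibly a point;
- a number $\lambda>0$;
- a test function $U$ on a ball of $X\times Y$, with lifts to $M_i\times P_i$ and $M_i'\times P_i$.

With $G=\lambda g+g_P$ and $G'=\lambda g'+g_P$, put
$$\Delta_{G,U}=\lim\mu_{G,U}-\lim\mu_{G',U}.$$
Let $A\subset X$ be the closure of the union, over all data, of the projections of the supports of these measures. We will show that $A$ is empty.

**Lemma 9.** *Let $U,U^*,w,w'$ be test functions.*

*(a) The measures $\lim T_{G,U}(dw\odot dw')$ and $\lim T_{G',U}(dw\odot dw')$ agree outside $A\times Y$.*

*(b) If $U=U^*$ on $A\times Y$, then $\Delta_{G,U}=\Delta_{G,U^*}$.*

**Proof.** (a) If $\zeta$ is a test function supported off $A\times Y$, then (6) shows that $\int T(d\zeta\odot dw)$ has the same limit on both sides. Now use the identity
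$$2\zeta\,dw\odot dw'=d(\zeta w)\odot dw'+d(\zeta w')\odot dw-d\zeta\odot d(ww').$$

(b) Put $w=U^*-U$ and let $\zeta$ be a cutoff. By (6), the derivative of $\Delta_{G,U+tw}(\zeta)$ in $t$ has two terms. The first is $\Delta_{G,U+tw}(\zeta w)$, which is zero. The second is the total mass of the difference of the two limits of $T(d\zeta\odot dw)$. By (a) this difference is carried by $A\times Y\subset\{w=0\}$, where both limits vanish by Lemma 8. $\square$

**Proposition 3.** *The set $A$ is empty.*

**Proof.** Suppose that it is not, and put $\sigma=1/100$.

*Step 1: localization.* By Lemma 4(a) and Baire's theorem, there are a piece $S$ with all $a_q\ge1$ and an open set $O\subset B(o,2r)$ such that $\emptyset\ne A\cap O\subset S$. Let $y,a,\Psi$ belong to this piece, and put $K=a\cdot y$.

Take any datum, and any point $(p,z_0)$ of its domain with $p\in A\cap O$. We will show that $\Delta_{G,U}$ vanishes near this point. Then all the measures $\Delta$ vanish over $O$, which contradicts $A\cap O\neq\emptyset$.

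Rescaling preserves (2) and the properties of $\Psi$ used below, so we may assume $\lambda=1$.

*Step 2: the doubled function.* Take $h$ near $(p,z_0)$ from Lemma 3(a), with our $\sigma$ and a large $\Lambda$. Put $U_0=2\Psi(y)+2h$, and write $U-U_0=u-v$, where $u$ and $v$ have semiconcave lifts to both products.

Let $\zeta_0$ be a cutoff supported in a small neighborhood of $(p,z_0)$, specified below. Adding the same function to $u$ and $v$, we may assume by (1) that $|\nabla^2\zeta_0|\le CG-\nabla^2u$ on both products. For small $t_1,t_2>0$, the function
$$f=h+t_1u+t_2v$$
has lifts with $|df|\le2\sigma$ and $\nabla^2f\le-(\Lambda-1)G$. On $X\times X\times Y$, define the symmetric functions
$$V(x,x',z)=K(x)+K(x')-|y(x)-y(x')|_1+f(x,z)+f(x',z),$$
$$\zeta(x,x',z)=\zeta_0(x,z)\,\zeta_0(x',z).$$

The first three terms of $V$ add up to
$$\sum_q\Big(2\min\big(y_q(x),y_q(x')\big)+(a_q-1)\big(y_q(x)+y_q(x')\big)\Big).$$
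This function has a semiconcave lift to any product of two smoothings of $X$, with constants independent of $\Lambda$.

On $M_i\times M_i'\times P_i$, consider the metrics
$$G_s=sg+(1-s)g'+g_P,\qquad0<s<1.$$
They all have the same connection, and their curvature operators are $R_s=sR+(1-s)R'+R_P$. Let $m$ be the dimension of this product. If $\Lambda$ is large enough, then $W=-\nabla^2V_i$ satisfies, for all $s$,
$$W\ge g+g'+g_P,\qquad R_s+\varepsilon_mW^2\ge0,\qquad|\nabla^2\zeta|\le CW.\tag{11}$$
From now on, constants may depend on $t_1,t_2,\zeta_0$, but not on $s$ or on the parameter $\kappa$ introduced below.

For $x\in S$, Lemma 4(b) gives $K(x')-K(x)\le2\sigma|xx'|$. Together with (2), this yields
$$V(x,x',z)\le V(x,x,z)-\tfrac14|xx'|\qquad(x\in A\text{ near }p).\tag{12}$$

Put $U^*=U_0+2t_1u+2t_2v=2\Psi(y)+2f$. It equals $V(x,x,z)$ when $x\in A$, and it has lifts with $|dU^*|\le9\sigma$.

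Adding a constant to $f$ only multiplies the measures by a constant, so we may assume $U^*(p,z_0)=0$. We take the support of $\zeta_0$ so small that:

- $|U^*|\le\sigma^2$ on it, and $|V|\le\sigma^2$ on the support of $\zeta$;
- the support of $\zeta$ lies in a set $\{H\ge\tau\}$ given by Lemma 3(b), with $\{H\ge0\}$ inside the domain of $V$;
- for $(x,z)$ near it, $V(x,\cdot,z)$ attains its maximum in the interior of a fixed small ball around $p$. This is possible by (12) at $x=p$.

The Lipschitz constant of $V$ is bounded, so this neighborhood can be chosen independently of $t_1$, $t_2$ and $\zeta_0$.

*Step 3: the two ends.* For $\kappa\ge2$, put
$$I_i(s)=\mu_{\kappa G_s,\,\kappa V_i}(\zeta_i).$$
By strict concavity, $V_i$ has exactly one critical point in the variable $x'$. Lemma 6 gives $I_i(1^-)=\mu_{\kappa G,\kappa\hat V_i}(\hat\zeta_i)$ on $M_i\times P_i$.

The functions $\hat V_i$ are smooth, concave and uniformly Lipschitz, and they converge to $\hat V=\max_{x'}V$. The maximum points converge uniformly, by uniform strict concavity, so $\hat\zeta_i$ converges uniformly to some $\hat\zeta$.

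The same holds for $I_i(0^+)$ on $M_i'\times P_i$, with the same limits $\hat V$ and $\hat\zeta$, because $V$ and $\zeta$ are symmetric. In particular, $\hat V$ is a test function.

On $A\times Y$, (12) gives $\hat V=U^*$ and $\hat\zeta=\zeta_0^2$. By Lemma 9(b),
$$J(\kappa):=\Delta_{\kappa G,\kappa U^*}(\zeta_0^2)=\lim\int_0^1I_i'(s)\,ds.\tag{13}$$

*Step 4: a bound on the derivative.* By (7), $I_i'(s)=\frac\kappa2\int\dot T(g-g')$, where $\dot T=\partial_t|_0\,T_{\kappa G_s,\,\kappa V+t\zeta}$. Explicitly, with brackets and norms taken for $G_s$,
$$\dot T(g-g')=(2\pi\kappa)^{-m/2}\,e^{\kappa V-\kappa|dV|^2/2}\Big[(g-g')\big(\zeta-\langle dV,d\zeta\rangle-\nabla^2\zeta\big)\,e^{\kappa(R_s+G_s+W)}\Big].$$

By (11) and Lemma 7, the positive measures
$$\beta_{i,s}=e^{-|dV|^2/2}\sum_k\big[(R_s+W^2)^kW^{m-2k}\big]$$
have mass at most $C_m$ on the support of $\zeta$, for every $s$. Also $|d\zeta|\le C/\sqrt{s(1-s)}$. By (4) and (11),
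$$|\dot T(g-g')|\le\frac{C\kappa^C}{\sqrt{s(1-s)}}\,\exp\Big(2\sigma^2\kappa-\frac{\kappa-2}{2}|dV|^2\Big)\,\beta_{i,s}.\tag{14}$$

Thus the $I_i'$ have a common integrable bound. They are also equi-Lipschitz on compact subintervals of $(0,1)$, by Proposition 1 applied to the $s$-derivative of the explicit density. So $\lim$ commutes with the integral in (13). With $\tau_s=\lim\dot T(g-g')$, we get
$$J(\kappa)=\frac\kappa4\int_0^1(\tau_s+\tau_{1-s})(X\times X\times Y)\,ds.\tag{15}$$

*Step 5: three regions.* We split $X\times X\times Y$ into the following sets.

(i) **The diagonal $\{x=x'\}$.** The function $y_q(x)-y_q(x')$ vanishes there. By Lemma 8, the limit of $\dot T(dy_q\odot dy_q)$ on the diagonal is the same whichever of the two factors $y_q$ is read on.

Write $\dot T$ as a difference of two admissible sequences. Apply Proposition 2 to both of them and to both factors, with a common partition, and let $\eta\to0$. This shows that $\tau_s$ vanishes on the diagonal.

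(ii) **The set $D=\{x\ne x',\ x\notin A,\ x'\notin A\}$.** Carry out the same construction on $M_i'\times M_i'\times P_i$ and on $M_i'\times M_i\times P_i$. On the last product, use the lifts obtained by exchanging the first two factors. Denote the three limit measures by $\tau_s^{MM'}=\tau_s$, $\tau_s^{M'M'}$ and $\tau_s^{M'M}$.

To pass from the first to the second, we replace the first factor and regard the other two as the auxiliary smoothing of a datum. Apply Lemma 9(a) to $\kappa V+t\zeta$ and differentiate in $t$. The limits of $\dot T(dy_q\odot dy_q)$ then agree where $x\notin A$, for $y_q$ read on either factor. By Proposition 2, so do the limits of $\dot T$ evaluated on the metric of either factor.

Hence $\tau_s^{MM'}=\tau_s^{M'M'}$ on $D$. Replacing the second factor gives $\tau_s^{M'M'}=\tau_s^{M'M}$ on $D$ in the same way. On the other hand, the exchange $x\leftrightarrow x'$ preserves $D$ and carries $\tau_s^{M'M}$ to $-\tau_{1-s}^{MM'}$. Therefore
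$$\tau_s(D)+\tau_{1-s}(D)=0.$$

(iii) **The remaining set $D'$.** Here $x\ne x'$ and, say, $x\in A$. By (12), $V$ gains at least $|xx'|/4$ when its second argument moves from $x'$ to $x$. Since $V_i$ is concave, its differential in that argument has norm at least $1/5$ near the point considered, for large $i$.

As $G_s\le g+g'+g_P$, the same lower bound holds for $|dV|$ in the metric $G_s$. By (14) and inner regularity,
$$|\tau_s|(D')\le\frac{C\kappa^C}{\sqrt{s(1-s)}}\;e^{(2\sigma^2-1/50)\kappa}.$$

Inserting (i), (ii) and (iii) in (15), we obtain
$$|J(\kappa)|\le Ce^{-\kappa/100}\qquad(\kappa\ge2).\tag{16}$$

*Step 6: the decay forces vanishing.* Let $m_0=\dim(M_i\times P_i)$. By the definition of $\mu$ and Proposition 1,
$$\kappa^{m_0/2}J(\kappa)=\sum_k\kappa^{m_0-k}\int e^{\kappa t}\,d\alpha_k(t)\qquad(\kappa>0).$$
The $\alpha_k$ are finite signed measures, carried by the limit values of $U^*-\frac12|dU^*|^2$. These values lie in $[-1/200,1/200]$, because $|U^*|\le\sigma^2$ and $|dU^*|\le9\sigma$.

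Multiply the right-hand side by $e^{\kappa/150}$. The result is an entire function of exponential type, with polynomial growth in the closed left half-plane. By (16), it tends to $0$ on the positive real axis. The Phragmén–Lindelöf principle in the two right quadrants gives polynomial growth there too. So the function is a polynomial, and hence it is zero.

Taking $\kappa=1$, we find that
$$\Delta_{G,\,U_0+2t_1u+2t_2v}(\zeta_0^2)=0$$
for all small $t_1,t_2>0$. The left-hand side is entire in $(t_1,t_2)$, so it also vanishes at $(\frac12,-\frac12)$. Thus $\Delta_{G,U}(\zeta_0^2)=0$ for every cutoff $\zeta_0$ supported in a fixed neighborhood of $(p,z_0)$. By polarization and density, $\Delta_{G,U}$ vanishes on that neighborhood. This is the contradiction announced in Step 1. $\square$

**Proof of Theorem 1.** The measures $\Phi_j(M_i)$ have bounded total variation by Proposition 1. Take $P_i$ to be a point and $U=0$ in Proposition 3. By (5), as $\lambda$ is arbitrary,
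$$\lim\Phi_j(M_i)=\lim\Phi_j(M_i')$$
for any two smoothings of $X$. Applied to two subsequences of one smoothing, this shows that there is only one weak limit point. So the sequence converges, and its limit depends only on $X$.

The anisotropic statement follows in the same way from Lemma 9(a) and (5). The functions $y_{p_i}^2$ and $y_{q_i}^2$ may be replaced by smooth lifts, since on each $M_i$ the gradients of their smoothings are bounded and converge almost everywhere. $\square$

## 8 Conclusion and future works

Under a lower bound on the curvature operator and on the volume, approximate distances determine all the curvature measures of a manifold. The limit spaces of this class carry canonical curvature measures, and no assumption on their singularities is needed.

Three questions remain open. The first is the conjecture under a lower bound on sectional curvature alone. We use the stronger hypothesis only through the positivity in Lemma 7 and the domination (4) of the curvature terms. For sectional curvature this positivity fails from dimension six on [12], so a different mass bound is needed.

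The second is the collapsed case, where strictly concave lifts do not exist and the limit must also depend on the topology of the fibres [1, 10]. The third is a rate of convergence comparable to the $O(\sqrt\varepsilon)$ of [7]. Our use of Baire's theorem and of analytic continuation gives none.
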